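\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{theom}[dfn]{Theorem}
\newtheorem{rem}[dfn]{Remark}
\newtheorem{fct}[dfn]{Fact}
\newtheorem{ex}[dfn]{Example}
\numberwithin{equation}{section}

\newcommand{\mf}{\mathfrak}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mf{g}}
\newcommand{\hg}{\widehat{\mf{g}}}
\newcommand{\eW}{\widetilde{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Adm}{\mathrm{Pr}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\ch}{\mathsf{ch}}
\DeclareMathOperator{\ind}{\mathsf{ind}}
\DeclareMathOperator{\Ver}{\mathsf{Ver}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ad}{Ad}
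\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}

\title[The Verlinde formula at admissible levels]
{The Verlinde formula at admissible levels via higher conformal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Admissible level, weight module, conformal block, Verlinde formula}
\subjclass{17B67, 17B69, 14F10}

\begin{document}

\begin{abstract}
At an admissible level, the Verlinde formula applied to the $S$-matrix of
Kac and Wakimoto returns integers which may be negative.
We show that these integers are Euler characteristics,
as suggested by Fuchs and Schweigert.
To simple weight modules over $L_k(\g)$, placed at points of $\mathbb{P}^1$,
we attach higher conformal blocks, the derived fibers of the sheaf of coinvariants.
For every simple Lie algebra $\g$ and every admissible level,
we prove that they are finite-dimensional and compute their Euler characteristic.
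Relaxed and spectrally flowed modules are included.
The Euler characteristic is the Verlinde number in all classical types,
in type $E$, and at principal levels in type $G_2$.
In the remaining cases we reduce this equality to the case of ordinary modules.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\g$ be a simple Lie algebra and $L_k(\g)$ the simple affine vertex operator
algebra at an admissible level $k$.
Kac and Wakimoto found that the characters of the admissible highest weight modules
span a representation of $SL_2(\Z)$ \cite{KW88,KW89}.
One can therefore form the Verlinde numbers
\begin{equation}\label{verlinde}
N_{\lambda\mu}^{\eta}=\sum_{\zeta}
\frac{S_{\lambda\zeta}\,S_{\mu\zeta}\,(S^{-1})_{\zeta\eta}}{S_{0\zeta}}.
\end{equation}
For $k\in\Z_{\geq0}$ they are dimensions of spaces of conformal blocks.
For fractional $k$ they can be negative, as Koh and Sorba observed \cite{KS88}
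(see \cite[Chapter 18]{DMS} for their general form).
They also differ from the fusion rules of Awata--Yamada \cite{AY} and
Feigin--Malikov \cite{FM}.
In the integrable case the Verlinde numbers are Euler characteristics of
a complex with homology in one degree \cite{Tel}.
Fuchs and Schweigert \cite[\S6.3]{FS} suggested that the negative numbers
might be Euler characteristics as well.

Later work showed that spectral flows and relaxed highest weight modules
must be taken into account \cite{Gab}.
A natural class containing them is that of Sato's weight-wise admissible modules
\cite{Sato}, some of which have nowhere convergent characters.
The problem of relating modular invariance to fusion in this class is raised in
\cite[\S1.3]{Sato}.

For $\mf{sl}_2$ the problem is well understood.
Ridout \cite{Rid} and Creutzig--Ridout \cite{CR} explained \eqref{verlinde}
through the quotient of a Grothendieck ring by the relaxed modules.
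The fusion rules they predicted are proved in \cite{C24,NORW}.
Their formalism has also been worked out for $\mf{sl}_3$ with denominator $2$ \cite{FRR}.
In arbitrary rank, there are results on ordinary modules
\cite{CHY,C19,AL,LW} and on conformal blocks in genus one \cite{AvEL}.
The negative Verlinde numbers, however, always involve non-ordinary modules.

\subsection{Main result}
Place simple weight-wise admissible $L_k(\g)$-modules $M_1,\dots,M_n$
at distinct points of $\mathbb{P}^1$.
Their coinvariants form a twisted $\cD$-module on a moduli stack of bundles.
We denote its derived fibers at the trivial bundle by $\sH_j(M_1,\dots,M_n)$.
The dual of $\sH_0$ is the usual space of conformal blocks.
We prove that $\bigoplus_j\sH_j$ is finite-dimensional, and that
\begin{equation}\label{intro}
\sum_{j\geq0}(-1)^j\dim\sH_j(M_1,\dots,M_n)
=\sum_{\zeta}S_{0\zeta}\,(S^{-1})_{\zeta0}\prod_{i=1}^n\frac{S_{M_i,\zeta}}{S_{0\zeta}}.
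\end{equation}
Here $S_{M,\zeta}$ is read off from the modular transformation of the character
of $M$, continued meromorphically. It is zero if that character converges nowhere.

More precisely, Theorem \ref{main} reduces the left side of \eqref{intro}
to ordinary modules, for every $\g$ and every admissible $k$.
Theorem \ref{mainV} gives \eqref{intro} itself, except in type $F_4$ and,
when $3$ divides the denominator of $k$, in type $G_2$.
In these two cases we prove \eqref{intro} only at the boundary levels.
At their other levels it is equivalent to a statement on ordinary modules
announced in \cite[Theorem C and Corollary D]{LW}, which we do not use.

The idea that relaxed modules should count as zero is taken from \cite{Rid,CR}.
The use of $\cD$-modules of coinvariants at admissible levels goes back to \cite{FM}.
We also use Mathieu's twisted localization \cite{Mat} and Arkhipov's twisting
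functor \cite{Ark}.
The new steps are the exactness of the sheaf of coinvariants across a non-integral
wall (Lemma \ref{exact}) and the vanishing of the Euler characteristic in the presence
of an invertible root vector (Lemma \ref{vanish}).
No tensor structure on weight modules is needed.

\subsection{Further problems}
We treat only genus zero and simple modules.
We also do not determine the individual spaces $\sH_j$.
In particular, the dimension of $\sH_0$ for relaxed modules of higher rank
is not computed here.

\subsection{Structure of the paper}
Section 2 fixes notation.
In Section 3 we study simple weight modules and define their Verlinde numbers.
Higher conformal blocks are defined in Section 4, where the main result is stated.
Section 5 contains its proof, and Section 6 some consequences.
The fusion rules of ordinary modules are discussed in Appendix \ref{app}.

\section{Preliminaries}

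\subsection{Twisted modules}
Let $G$ be the adjoint group of $\g$, let $T$ be a maximal torus with Lie algebra
$\mf{h}$, and let $W$ be the Weyl group.
We write $Q\subset P$ for the root and weight lattices, and
$Q^\vee\subset P^\vee$ for the coroot and coweight lattices.
The normalized invariant form identifies $\mf{h}$ with $\mf{h}^*$, so that
$P^\vee\subset P$.
For $\mu\in P_+$, let $E_\mu$ be the simple $\g$-module of highest weight $\mu$,
and let $E_{\mu^*}$ be its dual.

A \emph{module} means a smooth module of level $k$ over
$\hg=\g(\!(t)\!)\oplus\C K$.
We denote the Chevalley generators of $\hg$ by $e_i,h_i,f_i$ and the simple
reflections by $s_i$, including $i=0$.
A module has \emph{depth at most} $m\geq1$ if every vector lies in a
finite-dimensional subspace on which $t^m\g[\![t]\!]$ acts nilpotently.

The group $G(\!(t)\!)$ acts on $\hg$ by
$$\Ad_g X=gXg^{-1}+\Res(g^{-1}\partial_tg,X)\,K .$$
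Let $g_*M$ be the space $M$ on which $X$ acts as $\Ad_{g^{-1}}X$.
This operation preserves finiteness of depth.
For $\nu\in P^\vee$, the \emph{spectral flow} of $M$ is $M^\nu:=(t^{-\nu})_*M$.
Its $\mf{h}$-weights are those of $M$ shifted by $k\nu$.
If $\mf{h}$ acts semisimply, then $w_*M$ is defined up to isomorphism for
$w\in\eW:=W\ltimes P^\vee$.
These twists preserve the class of $L_k(\g)$-modules \cite{Li}.

\subsection{Admissible modules}
Write $\kappa:=k+h^\vee=p/p'$ with coprime positive integers $p,p'$.
Let $\theta$ and $\theta_s$ be the highest root and the highest short root. Put
$$(\vartheta,\Lambda):=\begin{cases}
(\theta,\ p'Q^\vee)&\text{if $p'$ is prime to the lacing number (principal case)},\\
(\theta_s,\ p'Q)&\text{otherwise (coprincipal case)}.
\end{cases}$$
We always assume that $k$ is admissible, which means that
$\ell:=p-1-\langle\rho,\vartheta^\vee\rangle\geq0$.
The levels with $\ell=0$ are the \emph{boundary} levels.

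For $\lambda\in\mf{h}^*$, let $L(\lambda)$ be the simple highest weight module of
level $k$, and $\lambda(h_i)$ the eigenvalue of $h_i$ on its highest weight vector.
Let $\widehat W(\lambda)$ be its integral Weyl group, and $\circ$ the dot action of
$\eW$ at level $k$, in which translations are scaled by $\kappa$.
Let $\Adm$ be the set of $\lambda$ for which $L(\lambda)$ is an $L_k(\g)$-module.
The modules $L(\mu)$ with $\mu\in\Adm_\Z:=\Adm\cap P$ are called \emph{ordinary}.

\begin{fct}[\cite{KW88,KW89,A16,AvE}]\label{KW}\
\begin{enumerate}
\item The set $\Adm$ is finite and consists of regular dominant weights.
If $\lambda\in\Adm$ and $\lambda(h_i)\notin\Z$, then $s_i\circ\lambda\in\Adm$.
Every $L_k(\g)$-module in the category $\mathcal{O}$ is semisimple.
\item We have $\Adm_\Z=\{\mu\in P_+\mid\langle\mu,\vartheta^\vee\rangle\leq\ell\}$.
These weights have integral Weyl group $W\ltimes\Lambda$, and they are the elements
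of $P$ in its open fundamental alcove.
\item Every $\lambda\in\Adm$ equals $y\circ\mu$ for some $\mu\in\Adm_\Z$ and some
$y\in\eW$ which sends all positive integral roots of $\mu$ to positive roots.
\item For $\lambda\in\Adm$, the trace of $e^{2\pi i\tau(L_0-c/24)+2\pi ix}$ on
$L(\lambda)$ converges on a non-empty open set of pairs $(\tau,x)$ to the meromorphic
function $\ch_\lambda=A_\lambda/A$.
Here $A$ is the normalized Weyl--Kac denominator, and
$$A_\lambda=\sum_{w\in\widehat W(\lambda)}\varepsilon(w)\,\mathbf{e}(w\circ\lambda+\rho),
\qquad \mathbf{e}(\beta)=e^{\pi i\tau(\beta,\beta)/\kappa+2\pi i(\beta,x)}.$$
\item The $\ch_\lambda$ are linearly independent, and there is an invertible matrix $S$ with
$$\ch_\lambda(-1/\tau,x/\tau)=e^{\pi ik(x,x)/\tau}\sum_{\zeta\in\Adm}S_{\lambda\zeta}\,\ch_\zeta(\tau,x).$$
\end{enumerate}
\end{fct}

\subsection{Twisted localization}
Let $X\in\hg$ be a real root vector.
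Since $\ad X$ is nilpotent, any module $M$ has an Ore localization $D_XM=M[X^{-1}]$.
For $b\in\C$, the \emph{twisted localization} $D_X^bM$ of \cite{Mat} consists of the
symbols $X^bv$ with $v\in D_XM$. An element $X'\in\hg$ acts by
\begin{equation}\label{twloc}
X'\cdot X^bv=\sum_{j\geq0}\binom{b}{j}X^{b-j}\bigl((-\ad X)^jX'\bigr)v.
\end{equation}
Given $m$, we have $(\ad X)^jt^{m'}\g[\![t]\!]\subset t^m\g[\![t]\!]$ for all $j$
once $m'$ is large.
Hence \eqref{twloc} shows that $D_X^b$ preserves smoothness and finiteness of depth.
It also preserves semisimplicity of the action of $\mf{h}$.

\section{Weight-wise admissible modules}

Following \cite[Definition 3.1]{Sato}, we call an $L_k(\g)$-module
\emph{weight-wise admissible} if it has two properties.
First, $\mf{h}$ acts semisimply.
Second, each $\mf{h}$-weight space is a sum of finite-dimensional generalized
$L_0$-eigenspaces, with eigenvalues whose real parts are bounded below.
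From now on a \emph{simple weight module} means a simple module of this kind.

\subsection{Simple modules}
On a simple weight module $L_0$ is semisimple, because its nilpotent part is an
endomorphism. So the following classification applies.

\begin{fct}[\cite{FT,Fer,Mat}]\label{FT}
Let $M$ be a simple module of non-zero level over the affine Kac--Moody algebra,
with finite-dimensional weight spaces.
\begin{enumerate}
\item For some base of the affine root system, there is a standard parabolic
subalgebra $\mf{l}\oplus\mf{u}$ with $\dim\mf{l}<\infty$ such that $M^{\mf{u}}$ is a
simple $\mf{l}$-module on which all root vectors of $\mf{l}$ act bijectively.
\item If $\mf{l}$ is not abelian, then
$M^{\mf{u}}\simeq D_{X_1}^{b_1}\cdots D_{X_l}^{b_l}N$ with $l\geq1$.
Here $N$ is a simple highest weight $\mf{l}$-module, and the $X_j$ are commuting
root vectors of $\mf{l}$ acting injectively on $N$.
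\end{enumerate}
\end{fct}

\begin{lem}\label{simple}
Every simple weight module is of one of the following types, where $w\in\eW$ and
$\lambda\in\Adm$:
\begin{itemize}
\item[(I)] $w_*L(\lambda)$;
\item[(II)] $D_{X_1}^{b_1}\cdots D_{X_l}^{b_l}\bigl(w_*L(\lambda)\bigr)$,
with $l\geq1$ and real root vectors $X_j$.
\end{itemize}
\end{lem}

\begin{proof}
The case $k=0$ is trivial, so let $k\neq0$ and apply Fact \ref{FT}.
A base is conjugate to the standard base or to its negative.
In the latter case, a non-zero vector of $M^{\mf{u}}$ would be killed by both
$\mf{h}t^{j}$ and $\mf{h}t^{-j}$ for large $j$, which contradicts $k\neq0$.
Thus $M$ is of type (I) if $\mf{l}$ is abelian.

Otherwise, let $\bar M$ be the simple module with $\bar M^{\mf{u}}=N$.
It has the form $w_*L(\lambda)$ with $\lambda\in\mf{h}^*$.
Being simple, it has no $X_j$-torsion.
Put $D:=D_{X_1}^{b_1}\cdots D_{X_l}^{b_l}\bar M$.
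The $X_j$ normalize $\mf{u}$, so $D^{\mf{u}}\simeq M^{\mf{u}}$.
The grading defined by the parabolic subalgebra is bounded above on $D$, so every
non-zero submodule meets $D^{\mf{u}}$.
Therefore $D^{\mf{u}}$ generates a simple submodule, which is isomorphic to $M$.

All root vectors of $\mf{l}$ are injective on $M$.
They are then bijective, since weight spaces are finite-dimensional.
So $M$ is stable under the $X_j^{-1}$.
As $D$ is simple over the localized enveloping algebra, we get $M=D$.

Finally, the modules $D_{X_1}^{b'_1}\cdots D_{X_l}^{b'_l}M$ depend polynomially on
$(b'_j)$, and are isomorphic to $M$ for integral $(b'_j)$.
Hence all of them are $L_k(\g)$-modules.
One of them contains $\bar M$, so $\lambda\in\Adm$.
\end{proof}

\subsection{Wall-crossing}
The next lemma is a known property of the twisting functor of \cite{Ark}.

\begin{lem}\label{wall}
Let $\lambda\in\Adm$. If $\lambda(h_i)\in\Z$, then $s_{i*}L(\lambda)\simeq L(\lambda)$.
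If $\lambda(h_i)\notin\Z$, there is an exact sequence
\begin{equation}\label{wallseq}
0\to L(\lambda)\to D_{f_i}L(\lambda)\to s_{i*}L(s_i\circ\lambda)\to0.
\end{equation}
\end{lem}

\begin{proof}
Put $L=L(\lambda)$, $e=e_i$ and $f=f_i$.
In the first case $\lambda(h_i)\geq0$, so $L$ is integrable over the $i$-th
$\mf{sl}_2$, and the claim follows.

In the second case $L$ is a direct sum of simple Verma modules over this $\mf{sl}_2$.
So $f$ is injective and $L=fL\oplus\ker e$.
Let $N\subset D_fL$ be a submodule strictly containing $L$.
Then $N$ contains $f^{-1}v$ for a non-zero weight vector $v\in L$ with $ev=0$.
The $h_i$-weight of $v$ is not an integer, so $e^jf^{-1}v$ is a non-zero multiple of
$f^{-j-1}v$.
Thus $\bigcap_jf^jN$ is a non-zero submodule on which $f$ is bijective.
It contains $L$, so it equals $D_fL$. This shows that $D_fL/L$ is simple.

Let $v_\lambda$ be the highest weight vector.
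The class of $f^{-1}v_\lambda$ is killed by $f$ and by the nilradical of the $i$-th
minimal parabolic subalgebra.
Its weight is $\lambda+\alpha_i$, and \eqref{wallseq} follows.
\end{proof}

For modules of type (I) and a sign $\epsilon$, we write $M\approx\epsilon M'$ if $M$
and $M'$ are joined by a chain of isomorphisms and of steps
\begin{equation}\label{step}
w_*L(\lambda)\approx-(ws_i)_*L(s_i\circ\lambda)\qquad(\lambda(h_i)\notin\Z).
\end{equation}
The sign $\epsilon$ is the parity of the number of steps.

\subsection{Meromorphic characters}
The character of a simple weight module has non-negative coefficients, so its domain
of absolute convergence is convex.
This domain has non-empty interior in type (I).
It is empty in type (II), where a root vector acts bijectively.

\begin{dfn}
For a simple weight module $M$, let $\Theta(M)$ be the meromorphic continuation of its
normalized character in type (I), and let $\Theta(M):=0$ in type (II).
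\end{dfn}

We have $\Theta(w_*M)=w\cdot\Theta(M)$ for the usual action of $\eW$ on functions of
level $k$. In particular $\Theta(M^\nu)=\Theta(M)^\nu$, where
$$F^\nu(\tau,x):=e^{2\pi ik(\nu,x)+\pi ik(\nu,\nu)\tau}F(\tau,x+\tau\nu).$$

\begin{lem}\label{reduce}
Let $M$ and $M'$ be of type (I).
\begin{enumerate}
\item We have $M\approx\pm L(\lambda)$ for some $\lambda\in\Adm$.
\item We have $M\approx\pm L(\mu)^\nu$ for some $\mu\in\Adm_\Z$ and $\nu\in P^\vee$.
\item We have $M\approx\epsilon M'$ if and only if $\Theta(M)=\epsilon\,\Theta(M')$.
In this case the weights of $M$ and $M'$ lie in the same coset of $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $M=w_*L(\lambda)$.
By Lemma \ref{wall} we may replace $w$ by any $ws_i$, at the cost of changing
$\lambda$ and the sign.
So we may assume that $w$ has length zero, and then $M$ is a highest weight module.

(2) Write $\lambda=y\circ\mu$ as in Fact \ref{KW} (3).
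No inversion of $y$ is integral for $\mu$.
Hence a reduced expression of $y$ gives a chain of steps \eqref{step}, and
$w_*L(\lambda)\approx\pm(wy)_*L(\mu)$.
Since $W$ fixes $L(\mu)$, the last module is a spectral flow of $L(\mu)$.

(3) The reflection $s_i$ sends $A$ to $-A$.
If $\lambda(h_i)\notin\Z$, it sends $A_{s_i\circ\lambda}$ to $A_\lambda$.
So $\Theta$ respects \eqref{step}.
The converse follows from (1) and the linear independence of the $\ch_\lambda$.
The assertion on weights follows from \eqref{wallseq}.
\end{proof}

\subsection{Verlinde numbers}
Let $\mathcal{V}$ be the span of the $\ch_\lambda$.
By Lemma \ref{reduce}, it contains every $\Theta(M)$, and it is spanned by the
$\ch_\mu^\nu$ with $\mu\in\Adm_\Z$.
For $F=\sum a_\lambda\ch_\lambda$ put
$$S_{F,\zeta}:=\sum_\lambda a_\lambda S_{\lambda\zeta},\qquad\langle F\rangle:=a_0 .$$

\begin{lem}\label{Smat}
For $\zeta\in\Adm$, $\mu\in\Adm_\Z$ and $\nu\in P^\vee$, we have $S_{0\zeta}\neq0$ and
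$$S_{F^\nu,\zeta}=e^{-2\pi i(\nu,\zeta)}S_{F,\zeta},\qquad
S_{\mu\zeta}=S_{0\zeta}\cdot\mathrm{tr}_{E_\mu}\,e^{-2\pi i(\zeta+\rho)/\kappa}.$$
\end{lem}

\begin{proof}
The first formula follows from Fact \ref{KW} (5) and
$\ch_\zeta(\tau,x-\nu)=e^{-2\pi i(\nu,\zeta)}\ch_\zeta(\tau,x)$.

The numerator $A_\mu$ is an alternating sum over $W$ of theta series of the lattice
$\kappa\Lambda$. Poisson summation gives
$$\sum_\zeta S_{\mu\zeta}A_\zeta=C\sum_{\beta\in\Lambda^*}\sum_{w\in W}
\varepsilon(w)\,e^{-2\pi i(w(\mu+\rho),\beta)/\kappa}\,\mathbf{e}(\beta),$$
with a constant $C$ independent of $\mu$.
We have $\zeta+\rho\in P+\kappa P^\vee\subset\Lambda^*$.
By regular dominance, $\mathbf{e}(\zeta+\rho)$ occurs with coefficient $1$ in
$A_\zeta$ and does not occur in the other numerators.
Comparing its coefficients and using Weyl's character formula gives the second formula.

If $S_{0\zeta}$ were zero, the two formulas would give $S_{F,\zeta}=0$ for all
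$F\in\mathcal{V}$. This is impossible since $S$ is invertible.
\end{proof}

\begin{dfn}
The \emph{Verlinde product} on $\mathcal{V}$ is defined by
$S_{F*F',\zeta}=S_{F,\zeta}S_{F',\zeta}/S_{0\zeta}$.
The \emph{Verlinde number} of simple weight modules $M_1,\dots,M_n$ is
$$\Ver(M_1,\dots,M_n):=\langle\Theta(M_1)*\cdots*\Theta(M_n)\rangle.$$
\end{dfn}

The structure constants of $*$ are the numbers \eqref{verlinde}.
With $S_{M,\zeta}:=S_{\Theta(M),\zeta}$, the number $\Ver$ is the right side of
\eqref{intro}. Lemma \ref{Smat} gives
\begin{equation}\label{flow}
F^\nu*F'=(F*F')^\nu .
\end{equation}
Since $\zeta+\rho\in\Lambda^*$, the alternating sum in the proof of that lemma is
anti-invariant in $\mu$ under the dot action of $W\ltimes\Lambda$.
Hence the $\ch_\mu$ with $\mu\in\Adm_\Z$ span a subring.
Its structure constants are given by the Kac--Walton formula
\begin{equation}\label{KacWalton}
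N_{\lambda\mu}^\eta=\sum_{w\in W\ltimes\Lambda,\ w\circ\eta\in P_+}
\varepsilon(w)\,[E_\lambda\otimes E_\mu:E_{w\circ\eta}]
\qquad(\lambda,\mu,\eta\in\Adm_\Z).
\end{equation}

\section{Higher conformal blocks}

\subsection{Sheaves of coinvariants}
Fix distinct points $z_1,\dots,z_n\in\C$ with $n\geq1$, and put $t_i=z-z_i$.
Let $R$ be the ring of regular functions on $\mathbb{P}^1\setminus\{z_1,\dots,z_n\}$.
We set
$$\mathcal{G}:=\prod_iG(\!(t_i)\!),\qquad
\mf{k}_m:=\bigoplus_it_i^m\g[\![t_i]\!],\qquad \mf{a}:=\g\otimes R.$$
By the residue theorem, $\mf{a}$ is a subalgebra of
$\bigoplus_i\g(\!(t_i)\!)\oplus\C K$, and it is stable under $G(R)$.

Let $\cB_m$ be the smooth stack of $G$-bundles on $\mathbb{P}^1$ trivialized over the
divisor $m\sum_iz_i$.
Let $Y$ be a smooth affine variety.
An element $\gamma\in\mathcal{G}(\cO(Y))$, used as a transition function, defines a map
$Y\to\cB_m$.
We call $\gamma$ an \emph{$m$-chart} if this map is smooth.
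Equivalently, at every point the elements $(\xi\gamma)\gamma^{-1}$, for tangent
vectors $\xi$, span $\bigoplus_i\g(\!(t_i)\!)$ modulo
$\mf{k}_m+\gamma\mf{a}\gamma^{-1}$.
The $m$-charts cover $\cB_m$.
As $H^1(\mathbb{P}^1,\cO)=0$, an example is
\begin{equation}\label{std}
Y=\prod_i\Bigl(G\times\bigoplus_{0<j<m}\g t_i^j\Bigr),\qquad
\gamma\bigl((g_i,X_i)_i\bigr)=(g_i\exp X_i)_i .
\end{equation}

Let $M_1,\dots,M_n$ be modules of depth at most $m$, and put $M=\bigotimes_iM_i$. Define
$$\cF_\gamma(M):=(\cO(Y)\otimes M)\big/\Ad_\gamma(\mf{a})\,(\cO(Y)\otimes M).$$
For a vector field $\xi$ on $Y$, the operator $\nabla_\xi:=\xi-(\xi\gamma)\gamma^{-1}$
commutes with $\Ad_\gamma(\mf{a})$, so it acts on $\cF_\gamma(M)$.
This is the standard localization construction.

\begin{fct}[see {\cite[Chapters 17 and 18]{FBZ}}]\label{loc}
The operators $\nabla_\xi$ make $\cF_\gamma(M)$ a module over a ring $\cD_\gamma$ of
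differential operators, twisted by a rational power of the determinant bundle.
These modules are the pullbacks of a twisted $\cD$-module $\cF(M)$ on $\cB_m$.
It is coherent if the $M_i$ are finitely generated.
\end{fct}

We call the tuple $(M_i)$ \emph{holonomic} if $\cF(M)$ is holonomic.
This does not depend on $m$, because the maps $\cB_{m+1}\to\cB_m$ are smooth and surjective.

\begin{dfn}
Choose an $m$-chart with a point $o\in Y$ such that $\gamma(o)=1$.
The \emph{higher conformal blocks} of $M_1,\dots,M_n$ are
$$\sH_j(M_1,\dots,M_n):=\Tor_j^{\cO(Y)}\bigl(\C_o,\cF_\gamma(M)\bigr).$$
\end{dfn}

Smooth maps are flat, so these spaces depend neither on the chart nor on $m$.
For a holonomic tuple their sum is finite-dimensional \cite[Chapter 3]{HTT}.
We then put
$$\ind(M_1,\dots,M_n):=\sum_j(-1)^j\dim\sH_j(M_1,\dots,M_n).$$

\begin{rem}
We have $\sH_0=M/\mf{a}M$.
The $\cD$-module $\cF(M)$ encodes the Ward identities and null vector equations for
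correlation functions.
After a local trivialization of the twist,
$\sH_j^*=\mathrm{Ext}^j_{\cD}(\cF(M),\widehat{\cO}_o)$.
So $\ind$ is the index of this system of equations on formal power series.
For highest weight modules, $o$ is the point where the Borel subalgebras at all the
insertions coincide.
The fusion rules of \cite{AY,FM} concern Borel subalgebras in general position.
\end{rem}

\subsection{Statement of main result}

\begin{theom}\label{main}
Let $\g$ be any simple Lie algebra and $k$ any admissible level.
Let $M_1,\dots,M_n$ be simple weight modules over $L_k(\g)$.
\begin{enumerate}
\item The tuple $(M_i)$ is holonomic.
\item If $\Theta(M_i)=0$ for some $i$, then $\ind(M_1,\dots,M_n)=0$.
\item Otherwise, use Lemma \ref{reduce} to write
$$\Theta(M_i)=\epsilon_i\,\ch_{\mu_i}^{\nu_i},\qquad
\ch_{\mu_1}^{\nu_1+\cdots+\nu_n}=\epsilon_0\,\ch_\lambda,$$
with signs $\epsilon_i$, $\mu_i\in\Adm_\Z$, $\nu_i\in P^\vee$ and $\lambda\in\Adm$.
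If $\lambda\notin P$, the index is zero. If $\lambda\in P$, then
$$\ind(M_1,\dots,M_n)=\epsilon_0\epsilon_1\cdots\epsilon_n\,
\dim\sH_0\bigl(L(\lambda),L(\mu_2),\dots,L(\mu_n)\bigr).$$
\end{enumerate}
\end{theom}

\begin{theom}\label{mainV}
Assume one of the following:
\begin{itemize}
\item $\g$ is of type $A$, $B$, $C$, $D$ or $E$;
\item $\g$ is of type $G_2$ and $k$ is principal;
\item $k$ is a boundary level.
\end{itemize}
Then, for all simple weight modules $M_1,\dots,M_n$,
$$\ind(M_1,\dots,M_n)=\Ver(M_1,\dots,M_n).$$
For the remaining pairs $(\g,k)$, this equality holds for all simple weight modules
if it holds for the ordinary ones.
\end{theom}

\section{Proof of main result}

We use the following observation throughout.
Let $g$ run through an algebraic family in $\mathcal{G}$ with smooth affine base.
Given $m$, there is $m'$ such that $g\mf{k}_{m'}g^{-1}\subset\mf{k}_m$ for all $g$ in
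the family.
Then $g\gamma$ is an $m$-chart whenever $\gamma$ is an $m'$-chart.
If the family contains $1$, the charts obtained in this way cover $\cB_m$.
We always take $m$ and $m'$ large enough for the modules in question.

\subsection{Holonomicity}

\begin{lem}\label{ordinary}
A tuple of simple ordinary modules is holonomic, and its blocks $\sH_j$ vanish for $j>0$.
\end{lem}

\begin{proof}
Let $\widetilde G$ be the simply connected cover of $G$.
The action of $\bigoplus_i\g[\![t_i]\!]$ on $M$ integrates to
$\prod_i\widetilde G[\![t_i]\!]$.
So the coherent module $\cF(M)$ is equivariant for this group.
The orbits of the group on $\cB_m$ correspond to isomorphism classes of $G$-bundles on
$\mathbb{P}^1$.
By Grothendieck's classification, a chart meets only finitely many of them.
The characteristic variety lies in the union of their conormal bundles, so $\cF(M)$ is
holonomic.
The orbit of the trivial bundle is open.
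There $\cF(M)$ is $\cO$-coherent, hence locally free.
\end{proof}

\begin{lem}\label{gauge}
Twisting by an element of $\mathcal{G}$ preserves holonomicity.
Twisting by an element of $G(R)$ does not change the spaces $\sH_j$.
\end{lem}

\begin{proof}
We have $\cF_\gamma(g_*M)=\cF_{g^{-1}\gamma}(M)$, which proves the first claim.
If $g\in G(R)$, this module also equals $\cF_{g^{-1}\gamma g}(M)$.
The family $g^{-1}\gamma g$ is a chart with value $1$ at $o$.
\end{proof}

\begin{lem}\label{holloc}
If $(M_1,\dots,M_n)$ is holonomic, then so is $(D_X^bM_1,M_2,\dots,M_n)$.
\end{lem}

\begin{proof}
Consider a chart $\gamma'=\exp(sX)\gamma$ on $Y'=\mathbb{A}^1\times Y$, where $X$ is
placed at $z_1$. Put
$$E:=-\nabla_{\partial_s}=X-\partial_s .$$
The operator $\partial_s$ is locally nilpotent and commutes with $X$.
So inverting $E$ on $\cO(Y')\otimes M$ is the same as inverting $X$.
More generally, the map
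$$E^bv\longmapsto\sum_{j\geq0}\binom{b}{j}(-\partial_s)^jX^{b-j}v$$
identifies $E^b(\cO(Y')\otimes M)[E^{-1}]$ with $\cO(Y')\otimes D_X^bM$.
It is compatible with functions, vector fields and the loop algebra.
Indeed, each compatibility is polynomial in $b$ and is clear for $b\in\Z$.
Since $E$ commutes with $\Ad_{\gamma'}(\mf{a})$, we obtain
$$\cF_{\gamma'}(D_X^bM)\simeq E^b\,\cF_{\gamma'}(M)[E^{-1}].$$

The ring $\cD_{\gamma'}$ is the tensor product of the Weyl algebra
$\C\langle s,E\rangle$ and $\cD_\gamma$.
The second factor acts through the operators
$\xi-\Ad_{\exp(sX)}\bigl((\xi\gamma)\gamma^{-1}\bigr)$.
Apply the Fourier transform in $s$, so that $E$ becomes a coordinate.
The right side above is then obtained from $\cF_{\gamma'}(M)$ by localizing away from
$E=0$ and tensoring with the rank one connection $E^b$.
All these operations preserve holonomicity \cite[Chapter 3]{HTT}.
\end{proof}

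\subsection{Exactness across a wall}

\begin{lem}\label{exact}
Let $0\to M_1\to D_fM_1\to M_1'\to0$ be the twist of \eqref{wallseq} by an element of
$\eW$. Let $M_2,\dots,M_n$ be any modules of finite depth.
Then the induced sequence
$$0\to\cF(M)\to\cF(D_fM)\to\cF(M')\to0$$
is exact.
\end{lem}

\begin{proof}
Only the injectivity needs proof.
Let $(e,h,f)$ be the corresponding twist of $(e_i,h_i,f_i)$, and let
$\varphi\colon SL_2\to G(\!(t_1)\!)$ be the associated homomorphism.
We use charts $\gamma'=\varphi(g)\gamma$ on $SL_2\times Y$.
Let $\mf{sl}_2$ act on
$$\cO(SL_2)\otimes\cO(Y)\otimes M$$
by the left regular representation on the first factor and by $(e,h,f)$ on $M_1$.
Up to signs and additive constants, these operators are of the form $\nabla_\xi$.
Hence they commute with $\Ad_{\gamma'}(\mf{a})$ and act on $N:=\cF_{\gamma'}(M)$.

The regular representation is locally finite.
So, as in Lemma \ref{holloc}, $\cF_{\gamma'}(D_fM)$ is the localization $N[f^{-1}]$ for
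this action.
Moreover, $e$ is locally nilpotent on $N$, and $h$ is semisimple with eigenvalues in
$\lambda(h_i)+\Z$.
A non-zero $h$-eigenvector killed by $f$ would therefore generate a
finite-dimensional $\mf{sl}_2$-module with non-integral weights.
This is impossible, so $N\to N[f^{-1}]$ is injective.
\end{proof}

\subsection{Vanishing of the index}

\begin{lem}\label{vanish}
Let $M_1,\dots,M_n$ be modules of finite depth on which $\mf{h}$ acts semisimply.
\begin{enumerate}
\item If no $\mf{h}$-weight of $M$ lies in $Q$, then $\sH_j=0$ for all $j$.
\item If the tuple is holonomic and a real root vector $X$ acts bijectively on some
$M_i$, then $\ind(M_1,\dots,M_n)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(Y,\gamma)$ be the chart \eqref{std}, with $T$ acting by conjugation.
In case (1), put $(Y',\gamma')=(Y,\gamma)$ and $Z=\{o\}$.
In case (2), put
$$Y'=\mathbb{A}^1\times Y,\qquad\gamma'=\exp(sX)\gamma,\qquad Z=\mathbb{A}^1\times\{o\},$$
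and let $T$ act on $\mathbb{A}^1$ through the $\mf{h}$-weight $\alpha\neq0$ of $X$.
In both cases $\gamma'$ is $T$-equivariant and $Z$ is $T$-stable.

For $h\in\mf{h}$, let $\xi_h$ be the corresponding vector field on $Y'$. Then
$$(\xi_h\gamma')\gamma'^{-1}=h-\gamma'h\gamma'^{-1}=h-\Ad_{\gamma'}h+c_hK,
\qquad c_h:=\sum_i\Res(\gamma'^{-1}\partial_{t_i}\gamma',h).$$
The function $c_h$ vanishes on $Z$, because root spaces are orthogonal to $\mf{h}$.
Since $h\in\mf{a}$, the operator $B_h:=\nabla_{\xi_h}+kc_h$ on $\cF_{\gamma'}(M)$ is
induced by $\xi_h-h$ on $\cO(Y')\otimes M$.
Thus the $B_h$ are simultaneously diagonalizable.
Modulo $Q$, their weights are the negatives of weights of $M$.

Put $N_j:=\Tor_j^{\cO(Y')}(\cO(Z),\cF_{\gamma'}(M))$.
Compute it with a $T$-equivariant free resolution $C_\bullet$ of $\cO(Z)$.
By the Leibniz rule the $B_h$ act on $N_j$, again diagonalizably and with the same
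constraint on weights.

To identify this action, let $I$ be the ideal of $Z$.
The complex $C_\bullet\otimes_{\cO(Y')}\cD_{\gamma'}$ is a free resolution of the right
module $\cD_{\gamma'}/I\cD_{\gamma'}$.
The Leibniz action on it lifts left multiplication by $B_h$.
So the action on $N_j$ depends only on $B_h$ modulo $I\cD_{\gamma'}$.

(1) Here $N_j=\sH_j$ and $B_h\in I\cD_{\gamma'}$.
So every $B_h$ acts by zero on $\sH_j$.
By assumption the weight $0$ does not occur, and hence $\sH_j=0$.

(2) Here $B_h\equiv\alpha(h)\,s\nabla_{\partial_s}$ modulo $I\cD_{\gamma'}$.
So $s\nabla_{\partial_s}$ is diagonalizable on $N_j$. Let $N_j^0$ be its kernel.
The operator $\nabla_{\partial_s}=\partial_s-X$ is bijective on $\cO(Y')\otimes M$,
since $X$ is bijective and $\partial_s$ is locally nilpotent.
It commutes with $\Ad_{\gamma'}(\mf{a})$ and with $\cO(Y)$.
Therefore it is bijective on $N_j=\Tor_j^{\cO(Y)}(\C_o,\cF_{\gamma'}(M))$.

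It follows that the kernel and the cokernel of $s$ on $N_j$ are both isomorphic to
$N_j^0$. Restriction from $Z$ to the point $s=0$ gives exact sequences
$$0\to\mathrm{coker}(s|_{N_j})\to\sH_j\to\ker(s|_{N_{j-1}})\to0.$$
Thus $\dim\sH_j=\dim N_j^0+\dim N_{j-1}^0$.
By holonomicity these numbers are finite, and almost all are zero.
Their alternating sum vanishes.
\end{proof}

\subsection{Reduction to ordinary modules}

\begin{proof}[Proof of Theorem \ref{main}]
(1) By Lemmas \ref{simple}, \ref{wall} and \ref{reduce} (2), every simple weight
module is obtained from an ordinary one by finitely many twists, twisted localizations
and passages to a quotient.
The first two operations preserve holonomicity by Lemmas \ref{gauge} and \ref{holloc}.
The third does so because $\cF$ is right exact.
We start from Lemma \ref{ordinary} and change one module at a time.

(2) The module $M_i$ is of type (II), so Lemma \ref{vanish} (2) applies.

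(3) Consider a step \eqref{step} in one of the arguments.
Lemma \ref{exact} gives a long exact sequence of higher blocks.
The middle tuple is holonomic by Lemma \ref{holloc}, and it has index zero by
Lemma \ref{vanish} (2).
So the step changes the sign of the index.
By Lemma \ref{reduce} (3),
$$\ind(M_1,\dots,M_n)=\epsilon_1\cdots\epsilon_n\,
\ind\bigl(L(\mu_1)^{\nu_1},\dots,L(\mu_n)^{\nu_n}\bigr).$$
Now twist by
$$g=\prod_{i\geq2}\Bigl(\frac{z-z_i}{z-z_1}\Bigr)^{\nu_i}\in T(R).$$
Up to factors in $T[\![t_i]\!]$, this element equals $t_i^{\nu_i}$ at $z_i$ for
$i\geq2$, and $t_1^{-\nu_2-\cdots-\nu_n}$ at $z_1$.
Those factors commute with spectral flows.
They also fix ordinary modules up to isomorphism, since they lift to
$\widetilde G[\![t_i]\!]$.
By Lemma \ref{gauge} and the sign rule just proved, the index on the right equals
$$\ind\bigl(L(\mu_1)^{\nu_1+\cdots+\nu_n},L(\mu_2),\dots,L(\mu_n)\bigr)
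=\epsilon_0\ind\bigl(L(\lambda),L(\mu_2),\dots,L(\mu_n)\bigr).$$
We conclude by Lemma \ref{vanish} (1) if $\lambda\notin P$, and by
Lemma \ref{ordinary} if $\lambda\in P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainV}]
If some $\Theta(M_i)$ is zero, both sides vanish.
Otherwise use the notation of Theorem \ref{main} (3), and put $\nu=\sum_i\nu_i$.
By \eqref{flow},
\begin{align*}
\Ver(M_1,\dots,M_n)
&=\epsilon_1\cdots\epsilon_n\bigl\langle(\ch_{\mu_1}*\cdots*\ch_{\mu_n})^\nu\bigr\rangle\\
&=\epsilon_0\epsilon_1\cdots\epsilon_n\langle\ch_\lambda*\ch_{\mu_2}*\cdots*\ch_{\mu_n}\rangle .
\end{align*}

Suppose that $\lambda\notin P$. By Lemma \ref{reduce} (3), this means $k\nu\notin P$.
The function in the first line is a combination of the $\ch_\eta^\nu$ with
$\eta\in\Adm_\Z$.
Each of these is $\pm\ch_{\lambda'}$ with $\lambda'\in k\nu+P$, so $\lambda'\neq0$.
Hence $\Ver=0=\ind$.

Suppose that $\lambda\in P$.
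Comparing the second line with Theorem \ref{main} (3), we are reduced to the ordinary
modules $L(\lambda),L(\mu_2),\dots,L(\mu_n)$.
Under the listed assumptions, this case is Proposition \ref{ordV}.
\end{proof}

\section{Applications}

\subsection{Finiteness of fusion rules}
Theorem \ref{main} (1) has the following consequence in degree zero.

\begin{cor}
For every $\g$ and every admissible $k$, the space of conformal blocks on
$\mathbb{P}^1$ of any tuple of simple weight modules is finite-dimensional.
\end{cor}

\subsection{The Verlinde coefficients}
Let $L(\eta)'$ be the contragredient of $L(\eta)$, formed weight space by weight space.
It is a simple weight module with character $\ch_\eta(\tau,-x)$.

\begin{cor}
Under the assumptions of Theorem \ref{mainV}, for all $\lambda,\mu,\eta\in\Adm$,
$$N_{\lambda\mu}^\eta=\sum_j(-1)^j\dim\sH_j\bigl(L(\lambda),L(\mu),L(\eta)'\bigr).$$
In particular, a negative Verlinde coefficient forces a non-zero block of odd degree.
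\end{cor}

\begin{proof}
It suffices to show that
$\langle\ch_\zeta*\Theta(L(\eta)')\rangle=\delta_{\zeta\eta}$.
Write $\ch_\eta=\epsilon\,\ch_\sigma^\nu$ with $\sigma\in\Adm_\Z$.
Then $\Theta(L(\eta)')=\epsilon\,\ch_{\sigma^*}^{-\nu}$.
Write also $\ch_\zeta^{-\nu}=\epsilon'\ch_{\zeta'}$.
By \eqref{flow}, the number in question is
$\epsilon\epsilon'\langle\ch_{\zeta'}*\ch_{\sigma^*}\rangle$.

By Theorem \ref{mainV}, the last bracket is $\ind(L(\zeta'),L(\sigma^*))$.
This vanishes if $\zeta'\notin P$.
If $\zeta'\in P$, it is the dimension $\delta_{\zeta'\sigma}$ of an ordinary two-point block.
Finally, $\zeta'=\sigma$ holds exactly when $\zeta=\eta$, and then $\epsilon=\epsilon'$.
\end{proof}

\subsection{Examples}

\begin{ex}
Let $\g=\mf{sl}_2$ and $k=-\frac43$.
In Dynkin labels, $\Adm=\{0,-\frac23,-\frac43\}$.
Let $\varpi$ be the fundamental coweight and $s$ the finite reflection. We have
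$$L(-\tfrac43)\simeq L(0)^{\varpi},\qquad
L(-\tfrac23)\approx-s_*L(-\tfrac43)\simeq-L(0)^{-\varpi}.$$
We also have $L(-\frac23)^{-\varpi}\simeq s_*L(-\frac23)\approx-L(-\frac43)$.
Together these give $L(0)^{3\varpi}\approx L(0)$. By Theorem \ref{main},
$$\ind\bigl(L(-\tfrac23),L(-\tfrac23),L(-\tfrac23)\bigr)=-1.$$
\end{ex}

\begin{ex}
Let $\g$ be arbitrary and let $k=-h^\vee+h^\vee/p'$ be a principal boundary level.
Any modules $M_i$ of type (I) satisfy $M_i\approx\pm L(0)^{\nu_i}$.
For $\nu\in P^\vee$, we have $k\nu\in P$ exactly when $\nu\in p'P^\vee$.
So the index is $\pm1$ if $\sum_i\nu_i\in p'P^\vee$, and it is $0$ otherwise.
\end{ex}

\appendix

\section{Fusion rules of ordinary modules}\label{app}

For $\lambda,\mu,\eta\in\Adm_\Z$, put
$n_{\lambda\mu}^\eta:=\dim\sH_0(L(\lambda),L(\mu),L(\eta^*))$.

\begin{fct}\label{ordfact}\
\begin{enumerate}
\item The $n_{\lambda\mu}^\eta$ are the structure constants of a commutative
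associative ring with basis $\Adm_\Z$ and unit $0$.
The number $\dim\sH_0(L(\mu_1),\dots,L(\mu_n))$ is the coefficient of the unit in the
product of the $\mu_i$.
See \cite{CHY}, \cite[Theorem 6.6]{AL} and \cite[Theorem A]{LW}.
\item If $\g$ is simply laced, the $n_{\lambda\mu}^\eta$ are the fusion rules of the
integrable modules of level $\ell$, that is, the numbers \eqref{KacWalton}.
See \cite[Corollary 7.4]{C19} and \cite[Theorem B]{LW}.
\end{enumerate}
\end{fct}

For types $B$, $C$ and $G_2$ we reduce to small fundamental weights, following the
strategy of Faltings \cite{Fal} in the integrable case.

\begin{prp}\label{ordV}
Under the assumptions of Theorem \ref{mainV}, we have
$n_{\lambda\mu}^\eta=N_{\lambda\mu}^\eta$ for $\lambda,\mu,\eta\in\Adm_\Z$.
Hence $\ind=\Ver$ for ordinary modules.
\end{prp}

\begin{proof}
The last assertion follows from the first by Fact \ref{ordfact} (1) and
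Lemma \ref{ordinary}.
The first is trivial for $\ell=0$ and known in the simply laced case.
So let $\ell\geq1$, and let $\g$ be of type $B$ or $C$, or of type $G_2$ with $k$ principal.

Put $|\mu|:=\langle\mu,\vartheta^\vee\rangle$.
Every fundamental weight $\omega$ has $|\omega|\leq2$.
In the principal case of type $C$, including $B_2$, we even have $|\omega|=1$.
In the other cases $\vartheta$ is a fundamental weight.

\emph{Step 1: an inequality.}
Let $V(\lambda)$ be the Weyl module induced from $E_\lambda$.
Consider a conformal block of $V(\lambda),V(\mu),L(\eta^*)$.
Insert a field from the maximal ideal of the universal affine vertex algebra.
The resulting correlation function vanishes near the third point, hence identically.
So the block factors through the largest $L_k(\g)$-module quotients of $V(\lambda)$
and $V(\mu)$.
By Fact \ref{KW} (1), these are $L(\lambda)$ and $L(\mu)$.

Let $s$ be the affine simple reflection of $W\ltimes\Lambda$.
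There is an exact sequence $V(s\circ\eta^*)\to V(\eta^*)\to L(\eta^*)\to0$ \cite{KW88}.
Taking coinvariants with $V(\lambda)\otimes V(\mu)$ gives
\begin{equation}\label{ineq}
[E_\lambda\otimes E_\mu:E_\eta]\ \geq\ n_{\lambda\mu}^\eta\ \geq\
[E_\lambda\otimes E_\mu:E_\eta]-[E_\lambda\otimes E_\mu:E_{s\circ\eta}].
\end{equation}

Let $\omega\in\Adm_\Z$ be fundamental.
A constituent $E_\beta$ of $E_\lambda\otimes E_\omega$ has $|\beta|\leq\ell+|\omega|$.
Suppose that $\beta=w\circ\eta$ with $w\neq1$. By regularity, $|\beta|\geq\ell+2$.
This is impossible if $|\omega|=1$, and then
$n_{\lambda\omega}^\eta=N_{\lambda\omega}^\eta$.

If $|\omega|=2$, we must have $|\beta|=\ell+2$, so $s\circ\beta=\beta-\vartheta$.
As $\vartheta$ is fundamental, $\beta-\vartheta+\rho$ is dominant.
It is also regular, so $s\circ\beta\in\Adm_\Z$ and $w=s$.
Now \eqref{KacWalton} and \eqref{ineq} give
$n_{\lambda\omega}^\eta\geq N_{\lambda\omega}^\eta$.

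\emph{Step 2: equality.}
Regard $n_\mu=(n_{\lambda\mu}^\eta)$ and $N_\mu=(N_{\lambda\mu}^\eta)$ as matrices with
rows $\lambda$ and columns $\eta$.
Let $E_\sigma$ be the spin representation in type $B$, the vector representation in
type $C$, and the $7$-dimensional representation in type $G_2$.
Then $|\sigma|=1$, so $n_\sigma=N_\sigma$ has entries
$[E_\lambda\otimes E_\sigma:E_\eta]$.

This symmetric matrix is irreducible, because the following moves join any weight to
$0$ inside $\Adm_\Z$.
\begin{itemize}
\item In type $B$, subtract $\frac12$ from the non-zero coordinates and add $\frac12$
to the others.
\item In type $C$, remove a box from the partition.
\item In type $G_2$, subtract $\theta_s$ if the result is dominant, and subtract
$\theta-\theta_s$ otherwise.
\end{itemize}

Let $d$ be its Perron--Frobenius eigenvector, normalized by $d_0=1$.
Both $n_\omega$ and $N_\omega$ commute with $n_\sigma$, so both preserve the line $\C d$.
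The row $\lambda=0$ shows that both eigenvalues equal $d_\omega$.
Thus the non-negative matrix $n_\omega-N_\omega$ kills the positive vector $d$, and it
must be zero.

Finally, the fundamental weights in $\Adm_\Z$ generate the ring defined by
\eqref{KacWalton}, by induction on the dominance order.
The two rings therefore coincide.
\end{proof}

\begin{thebibliography}{NORW}

\bibitem[AL]{AL} V.~Alekseev and J.~Liu,
\emph{Vector bundles of coinvariants for admissible affine vertex operator algebras},
arXiv:2609.09154.

\bibitem[Ara]{A16} T.~Arakawa,
\emph{Rationality of admissible affine vertex algebras in the category $\mathcal{O}$},
Duke Math. J. 165 (2016).

\bibitem[AvE]{AvE} T.~Arakawa and J.~van Ekeren,
\emph{Modularity of relatively rational vertex algebras and fusion rules of principal affine $W$-algebras},
Comm. Math. Phys. 370 (2019).

\bibitem[AvEL]{AvEL} T.~Arakawa, J.~van Ekeren and H.~Li,
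\emph{Modular invariance of characters of quasi-lisse vertex algebras},
arXiv:2605.29921.

\bibitem[Ark]{Ark} S.~Arkhipov,
\emph{Algebraic construction of contragradient quasi-Verma modules in positive characteristic},
Adv. Stud. Pure Math. 40 (2004).

\bibitem[AY]{AY} H.~Awata and Y.~Yamada,
\emph{Fusion rules for the fractional level $\widehat{sl}(2)$ algebra},
Mod. Phys. Lett. A 7 (1992).

\bibitem[Cre1]{C19} T.~Creutzig,
\emph{Fusion categories for affine vertex algebras at admissible levels},
Selecta Math. 25 (2019).

\bibitem[Cre2]{C24} T.~Creutzig,
\emph{Resolving Verlinde's formula of logarithmic CFT}, arXiv preprint (2024).

\bibitem[CHY]{CHY} T.~Creutzig, Y.-Z.~Huang and J.~Yang,
\emph{Braided tensor categories of admissible modules for affine Lie algebras},
Comm. Math. Phys. 362 (2018).

\bibitem[CR]{CR} T.~Creutzig and D.~Ridout,
\emph{Modular data and Verlinde formulae for fractional level WZW models I, II},
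Nucl. Phys. B 865 (2012) and 875 (2013).

\bibitem[DMS]{DMS} P.~Di Francesco, P.~Mathieu and D.~S\'en\'echal,
\emph{Conformal Field Theory}, Springer, 1997.

\bibitem[Fal]{Fal} G.~Faltings,
\emph{A proof for the Verlinde formula}, J. Algebraic Geom. 3 (1994).

\bibitem[FRR]{FRR} J.~Fasquel, C.~Raymond and D.~Ridout,
\emph{Modularity of admissible-level $\mf{sl}_3$ minimal models with denominator $2$},
arXiv preprint (2024).

\bibitem[FM]{FM} B.~Feigin and F.~Malikov,
\emph{Modular functor and representation theory of $\widehat{sl}_2$ at a rational level},
Contemp. Math. 202 (1997).

\bibitem[Fer]{Fer} S.~Fernando,
\emph{Lie algebra modules with finite-dimensional weight spaces I},
Trans. Amer. Math. Soc. 322 (1990).

\bibitem[FBZ]{FBZ} E.~Frenkel and D.~Ben-Zvi,
\emph{Vertex Algebras and Algebraic Curves}, 2nd ed., Amer. Math. Soc., 2004.

\bibitem[FS]{FS} J.~Fuchs and C.~Schweigert,
\emph{A representation theoretic approach to the WZW Verlinde formula},
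arXiv:hep-th/9707069.

\bibitem[FT]{FT} V.~Futorny and A.~Tsylke,
\emph{Classification of irreducible nonzero level modules with finite-dimensional weight spaces for affine Lie algebras},
J. Algebra 238 (2001).

\bibitem[Gab]{Gab} M.~Gaberdiel,
\emph{Fusion rules and logarithmic representations of a WZW model at fractional level},
Nucl. Phys. B 618 (2001).

\bibitem[HTT]{HTT} R.~Hotta, K.~Takeuchi and T.~Tanisaki,
\emph{$D$-Modules, Perverse Sheaves, and Representation Theory}, Birkh\"auser, 2008.

\bibitem[KW1]{KW88} V.~Kac and M.~Wakimoto,
\emph{Modular invariant representations of infinite-dimensional Lie algebras and superalgebras},
Proc. Nat. Acad. Sci. USA 85 (1988).

\bibitem[KW2]{KW89} V.~Kac and M.~Wakimoto,
\emph{Classification of modular invariant representations of affine algebras},
Adv. Ser. Math. Phys. 7 (1989).

\bibitem[KS]{KS88} I.~G.~Koh and P.~Sorba,
\emph{Fusion rules and (sub)modular invariant partition functions in nonunitary theories},
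Phys. Lett. B 215 (1988).

\bibitem[Li]{Li} H.~Li,
\emph{The physics superselection principle in vertex operator algebra theory},
J. Algebra 196 (1997).

\bibitem[LW]{LW} J.~Liu and X.~Wang,
\emph{Knizhnik--Zamolodchikov connection and a Kazhdan--Lusztig correspondence at admissible levels},
arXiv:2612.08440.

\bibitem[Mat]{Mat} O.~Mathieu,
\emph{Classification of irreducible weight modules}, Ann. Inst. Fourier 50 (2000).

\bibitem[NORW]{NORW} H.~Nakano, F.~Orosz Hunziker, A.~Ros Camacho and S.~Wood,
\emph{Fusion rules and rigidity for weight modules over the simple admissible affine $\mf{sl}(2)$ and $\mathcal{N}=2$ superconformal vertex operator superalgebras},
arXiv preprint (2024).

\bibitem[Rid]{Rid} D.~Ridout,
\emph{$\widehat{\mf{sl}}(2)_{-1/2}$: a case study}, Nucl. Phys. B 814 (2009).

\bibitem[Sat]{Sato} R.~Sato,
\emph{Equivalences between weight modules via $\mathcal{N}=2$ coset constructions},
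arXiv preprint (2016).

\bibitem[Tel]{Tel} C.~Teleman,
\emph{Lie algebra cohomology and the fusion rules}, Comm. Math. Phys. 173 (1995).

\end{thebibliography}

\end{document}
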